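\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb}

\newcommand{\Aff}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\calZ}{{\mathcal Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Ubar}{{\overline U}}
\newcommand{\Mah}{{\mathsf M}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\divv}{div}

\newtheorem{theorem}{Theorem}[section]
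\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\usepackage{hyperref}

\begin{document}

\title[Bertini theorems over the integers]{Bertini theorems with conditions along a subscheme for affine schemes over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a regular quasi-projective scheme of dimension $m$ over $\Z$.
The arithmetic Bertini problem asks for a hypersurface that meets $X$ in a
regular scheme of dimension $m-1$. Assuming the $abc$ conjecture and an
auxiliary conjecture, Poonen \cite{P04} showed that such hypersurfaces have
density $\zeta_X(m+1)^{-1}$. The obstacle to an unconditional proof is that
one must control large square factors of a discriminant of high degree.
Bhargava, Shankar and Wang \cite{BSW1,BSW2} overcame it for the affine and
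projective lines. In higher dimension there are results over a discrete
valuation ring \cite{JS,GK}, and results that exclude singular points up to a
bound on the residue characteristic \cite{Wang}.

Over a field, many applications need more than the existence of one smooth
section. The hypersurface can be made to contain a smooth subscheme of less
than half the dimension: see \cite{KA} for infinite fields and \cite{P08} for
finite fields. On an affine variety over an infinite field, a theorem of Swan
\cite{Swan} moves a section of a vector bundle into general position without
changing it along a given closed subscheme. Over $\Z$, hypersurfaces containing
a given subscheme were constructed in \cite{GLL}, but with no control of
regularity. We prove arithmetic analogues of both theorems for affine schemes,
with no unproved hypothesis.

By convention, the empty scheme is regular of every dimension. If $f$ is a
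function on a scheme $U$ of finite type over $\Z$, a {\em singular point} of
$f$ is a closed point $P\in U$ with $f\in\mm_{U,P}^2$. When $U$ is regular of
pure dimension $m$, the function $f$ has no singular point if and only if its
zero scheme is regular of pure dimension $m-1$.

\begin{theorem}\label{T:main}
Let $A$ be a finitely generated ring, $I$ an ideal, and $M$ a finitely
generated $A$-module. Let $U$ be a regular locally closed subscheme of
$\Spec A-V(I)$, of pure dimension $m$. Assume that $M|_U$ is locally free of
rank $r\le m-2$. Then every coset of $IM$ in $M$ contains an element whose zero
scheme in $U$ is regular of pure dimension $m-r$.
\end{theorem}

The case $I=A$ says that on a regular affine scheme of finite type over $\Z$ and
pure dimension $m$, every vector bundle of rank $r\le m-2$ has a section whose
zero scheme is regular of codimension $r$. In particular, if $m\ge3$, every
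divisor class contains a regular effective divisor. Another consequence is an
analogue of the existence statement of \cite{P08}.

\begin{theorem}\label{T:containing}
Let $X$ be a regular closed subscheme of $\Aff^n_\Z$ of pure dimension $m\ge3$.
Let $Z$ be a closed subscheme of $\Aff^n_\Z$, and put $V:=Z\cap X$.
\begin{enumerate}
\item[(i)] If $V$ is regular of dimension $\ell$ and $m>2\ell$, then there is a
hypersurface $H\supseteq Z$ such that $H\cap X$ is regular of pure dimension
$m-1$.
\item[(ii)] For arbitrary $V$, such a hypersurface exists if and only if there
is a polynomial $f$ vanishing on $Z$ such that no singular point of $f|_X$ lies
in $V$.
\end{enumerate}
\end{theorem}

Repeated use of (i) puts $V$ on a regular complete intersection in $X$ of any
dimension between $\max(2,2\ell)$ and $m$. These are existence theorems for
affine schemes. We do not obtain the projective case or Poonen's density, and
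the method does not reach zero schemes of dimension less than $2$.

The proof starts from a function $x$ with finitely many singular points and
replaces it by $x+x^2g(x)+L\Pi$, where $g$ is a polynomial in one variable and
$L$ is an integer. In Sections \ref{S:fibres}--\ref{S:belyi} we construct a
function $\Pi$ that vanishes where no change is allowed, is nonzero at the
singular points, and is such that the critical values of $(x,\Pi)$ lie on
finitely many graphs of polynomials. This uses the degree-lowering argument of
Belyi \cite{Belyi}, applied fibre by fibre as in \cite{Par}. The choice of $g$
then becomes a sieve problem for polynomials in one variable with some
coefficients prescribed. Sections \ref{S:small}--\ref{S:large} solve it by
sorting the singular points according to their norm, in the manner of the closed
point sieve of \cite{P04}.

\section{Singular points in finitely many fibres}\label{S:fibres}

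Most of the paper is devoted to the following special case.

\begin{proposition}\label{P:core}
Let $A$ be a finitely generated ring and let $a,f_0\in A$. Assume that
$U:=\Spec A[1/a]$ is regular, and that $U_\Q$ is empty or of pure dimension
$n\ge2$. Then some element of $f_0+aA$ has no singular point on $U$.
\end{proposition}

We keep this notation through Section~\ref{S:belyi}. Finitely many primes can be
handled by the $p$-th power device of \cite{P04}.

\begin{lemma}[Singularities over finitely many primes]\label{L:local}
Let $S$ be a finite set of primes. Then some element of $f_0+aA$ has no singular
point on $U$ over $S$.
\end{lemma}

\begin{proof}
We show by noetherian induction that for each closed subset $Y$ of $U$ lying
over $S$, some element of $f_0+aA$ has no singular point in $Y$. Suppose that
$Y\ne\emptyset$. Choose $b\in aA$ such that $W:=Y_{\rm red}-V(b)$ is nonempty
and smooth over a single $\F_p$, and such that $\Omega^1_W$ has a basis
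$dt_1,\dots,dt_k$ with $t_i\in A$. Let $\partial_1,\dots,\partial_k$ be the dual
basis. By induction, some $f_1\in f_0+aA$ has no singular point in $Y\cap V(b)$.
The same is then true of
\[
 f:=f_1+(bg_1)^pt_1+\dots+(bg_k)^pt_k+(bh)^p
\]
for all $g_i,h\in A$. On $W$ we have $\partial_if=\partial_if_1+(bg_i)^p$. Put
$W_i:=W\cap\{\partial_1f=\dots=\partial_if=0\}$. Using the Chinese remainder
theorem, choose $g_1,\dots,g_k$ in turn so that $\partial_if$ is nonzero at some
closed point of each irreducible component of $W_{i-1}$. Then
$\dim W_i\le k-i$. Finally choose $h$ so that $f$ does not vanish on the finite
set $W_k$. Now $f|_W$ has no singular point, so $f$ has none in $Y$.
\end{proof}

This proves Proposition~\ref{P:core} when $U_\Q$ is empty, so assume that it is
not. By generic smoothness, there is an integer $c$ such that $f_0+ac$ cuts out
a smooth divisor on $U_\Q$. Its singular points lie over finitely many primes,
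and Lemma~\ref{L:local} gives $t\in A$ such that $f_0+at$ has no singular point
over these primes. Choose ring generators $t_1=1,t_2=t,t_3,\dots,t_\nu$ of $A$,
and put
\[
 z_0:=af_0,\qquad z_i:=a^2t_i\quad(1\le i\le\nu),\qquad
 \Lambda:=z_0+\Z z_1+\dots+\Z z_\nu .
\]
The singular points of a function over $p$ depend only on its class modulo
$p^2$. Hence for each finite set of primes, there is a congruence class of linear
forms in $\Lambda$ having no singular point over that set.

Write $(z)$ for the ideal generated by the $z_i$ in $\Z[z_0,\dots,z_\nu]$. The
image of $\Lambda+(z)^2$ in $A$ is contained in $a(f_0+aA)$, and $a$ is a unit on
$U$. {\em It therefore suffices to find an element of $\Lambda+(z)^2$ with no
singular point on $U$.}

\section{Singular points in a pencil}\label{S:pencil}

The $z_i$ define immersions of $U_\Q$ into $\Aff^{\nu+1}-\{0\}$ and into
$\PP^\nu$. Let $X'$ be the closure of $U_\Q$ in $\PP^{\nu+1}\supset\Aff^{\nu+1}$.
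By resolution of singularities, $U_\Q$ has a smooth projective compactification
$\Ubar$, with simple normal crossings boundary, that maps to the blow-up of
$\PP^{\nu+1}$ at the origin. Let $E_0$ and $E_\infty$ be the pullbacks of the
exceptional divisor and of the hyperplane at infinity. They are disjoint
effective divisors supported on the boundary. The boundary divides $\Ubar$ into
smooth locally closed {\em strata}, of which $U_\Q$ is the open one.

Given $x_0,x_1\in\Lambda$, put $x_c:=(1-c)x_0+cx_1$. Then
\[
 \divv x_c=E_0-E_\infty+D_c,
\]
where $D_c$ is the pullback of a hyperplane of $\PP^\nu$. Let $\Theta$ be the set
of $c\in\C$ such that $x_c$ and $dx_c$ have a common zero on $U(\C)$.

\begin{lemma}\label{L:pencil}
We can choose $x_0,x_1\in\Lambda$ with the following properties.
\begin{enumerate}
\item[(i)] For each prime $p$, at least one of $x_0,x_1$ has no singular point
over $p$.
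\item[(ii)] The set $\Theta$ is finite. For $\theta\in\Theta$, the singularities
of $D_\theta\cap U_\C$ are ordinary double points, and $D_\theta$ is transverse to
every boundary stratum.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that (ii) holds for a general pencil. Work over $\C$, and let $Y$ run
over the closures in $\PP^\nu$ of the components of $U_\C$. Each boundary stratum
is a finite union of smooth pieces that map smoothly onto smooth locally closed
subvarieties $W\subset\PP^\nu$ of dimension less than $n$. A hyperplane lying on
none of the dual varieties $W^\vee$ pulls back to a divisor transverse to the
boundary strata. By biduality \cite[Chapter~1]{GKZ}, each $Y^\vee$ differs from
all the $W^\vee$ and from the duals of the other components. Moreover, if $Y^\vee$
is a hypersurface, then its general point is a hyperplane tangent to the smooth
locus of $Y$ at just one point, where it cuts out an ordinary double point. A
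general line meets these hypersurfaces at general points and misses the other
$Y^\vee$. This gives (ii).

Now choose $x_0\in\Lambda$ general. Its singular points lie over a finite set of
primes. Choose $x_1$ general in a congruence class having no singular point over
that set; congruence classes are Zariski dense.
\end{proof}

Put $\calU:=U_\Q\times\Aff^1$, with coordinate $c$ on the second factor. We regard
$x:=x_c$ as a function on $\calU$, and $d$ denotes the differential relative to
$\Aff^1$. The finitely many points of $\calU$ where $x=dx=0$ will be called
{\em nodes}. For any second function $y$, the critical locus $dx\wedge dy=0$ passes
through the nodes. The next lemma separates the part that does so from the part
that approaches the origin of $\Aff^{\nu+1}$. It is here that we need $n\ge2$.

\begin{lemma}[Splitting the critical locus]\label{L:split}
Suppose that $\Theta\ne\emptyset$. Then there are $y\in(z)\Z[c,z]$ and
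$h_1,h_2\in\Z[c,\xi,\eta]$, of positive degree in $\eta$, such that
\begin{enumerate}
\item[(i)] $(h_1h_2)(c,x,y)$ vanishes at every point of $\calU$ where
$dx\wedge dy=0$;
\item[(ii)] $\eta$ divides $h_1$, and $h_2(c,x,y)$ vanishes at the nodes;
\item[(iii)] the product $\delta(c,\xi)$ of the leading coefficients and the
resultant of $h_1$ and $h_2$ with respect to $\eta$ satisfies
$\delta(\theta,0)\ne0$ for all $\theta\in\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We test Zariski closures of constructible sets by convergent sequences of complex
points. Near a point of $\Ubar$ we can write $x_c=\sigma_c\prod t_i^{k_i}$, where
the $t_i$ are now local equations of the boundary components, $\prod t_i^{k_i}$ has
divisor $E_0-E_\infty$, and $\sigma_c$ is a local equation of $D_c$. Thus:
\begin{equation}\label{E:limit}
 \text{if $(P_j,c_j)\to(P,\theta)$ in $\Ubar\times\Aff^1$ and $x(P_j,c_j)\to0$,
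 then $P\in E_0\cup D_\theta$.}
\end{equation}

\medskip\noindent{\em Step 1: a surface through the nodes.}
Let $H\subset X'\times\Theta$ be the subscheme defined by the linear form $x$,
where $\Theta$ is viewed as a reduced finite $\Q$-scheme. Its fibre over $\theta$
is the image of $E_0\cup D_\theta$. Since $E_0$ maps to a point and $n\ge2$, we have
$\dim(H-\calU)\le n-2$.

Near a node, the scheme $dx=0$ is a smooth curve, \'etale over $\Aff^1$. Let
$\Gamma$ be the closure in $\PP^{\nu+1}\times\Aff^1$ of its components through the
nodes. We claim that $\Gamma\cap H$ is the reduced scheme of nodes. Indeed, let $P$
be a boundary point in $E_0\cup D_\theta$. If $\sigma_\theta(P)=0$, then $\sigma_c$
and the $t_i$ are part of a coordinate system near $(P,\theta)$. Otherwise some
$k_i$ is positive, and $t_i\,\partial(\log x)/\partial t_i$ tends to $k_i$. In both
cases $dx$ has no zero in $\calU$ near $(P,\theta)$, and the claim follows.

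For large $e_0$, forms of degree $e_0$ with coefficients in $\Q[c]$ that vanish on
$\Gamma$ therefore restrict to all sections of $\OO_H(e_0)$ that vanish at the
nodes. Take $n-1$ such forms with general restrictions, and dehomogenize them to
get $b_1,\dots,b_{n-1}\in\Q[c,z]$. By Bertini's theorem, the common zero set
$\calZ$ of these forms on $H$ is a finite subset of $\calU$ with the following
properties. At a point of $\calZ$ other than a node, $dx,db_1,\dots,db_{n-1}$ are
independent. At a node, the $db_i$ are independent, and the Hessian of $x$ is
nonzero on their common kernel.

\medskip\noindent{\em Step 2: a function whose critical locus near $\calZ$ lies on
this surface.}
Let $\calA$ be the coordinate ring of $(X'\cap\Aff^{\nu+1})\times\Aff^1$, let $\OO$
be its semilocalization at $\calZ$, and put $(b):=(b_1,\dots,b_{n-1})$. Choose
$u\in\calA$, nonzero at each point of $\calZ$, such that $du,db_1,\dots,db_{n-1}$ is
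a basis of the relative differentials over $\OO$. Write
$dx=\mu\,du+\sum\mu_i\,db_i$. At a point of $\calZ$ other than a node, $\mu$ is a
unit. At a node, $d\mu,db_1,\dots,db_{n-1}$ are independent by the Hessian
condition, so $\mu,b_1,\dots,b_{n-1}$ generate the ideal of $\Gamma$; and the
$\mu_i$ vanish on $\Gamma$. Hence $\mu_i\equiv\lambda_i\mu\bmod(b)$ for some
$\lambda_i\in\OO$.

Let $w\in\calA$ be a common denominator of the $\lambda_i$ that is nonzero on
$\calZ$. A sequence of zeros of $(w,b)$ along which $(c,x)\to(\theta,0)$ would
accumulate at a point of $\calZ$, which is impossible. By the Nullstellensatz there
is a polynomial $W(c,x)$, nonzero at every $(\theta,0)$, that lies in the ideal
$(w,b)$ of $\calA$. Choose $\tilde\lambda_i\in\calA$ congruent to $W\lambda_i$
modulo $(b)\OO$. For $\gamma\in\Q$, put
\[
 y_1:=Wu+\sum\tilde\lambda_ib_i+\gamma\sum b_i^2,\qquad
 \omega:=du+\sum\lambda_i\,db_i .
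\]
Writing $b$ for the column vector of the $b_i$, we have
\[
 dx=\mu\,\omega+\sum(B_1b)_i\,db_i,\qquad
 dy_1=\mu'\omega+\sum(B_2b+2\gamma b)_i\,db_i,
\]
where $B_1,B_2$ are matrices over $\OO$ and
$\mu'\equiv W+u\mu\,\partial W/\partial x\bmod(b)$. So $dx\wedge dy_1=0$ implies
\[
 (\mu'B_1-\mu B_2-2\gamma\mu)\,b=0 .
\]
At a node, $\mu=0$ and $\mu'\ne0$, and $B_1$ is invertible because the Hessian is
nondegenerate. At the other points of $\calZ$ we have $\mu\ne0$. So for general
$\gamma$ the displayed matrix is invertible on $\calZ$. Then, near $\calZ$, the
critical locus of $(x,y_1)$ is contained in $\{b=0\}$.

This property, and the nonvanishing of $y_1$ on $\calZ$, are preserved if we multiply
$y_1$ by a polynomial $v(c)$ with no zero in $\Theta$ and add an element of $(b)^3$.
The ideal $(b)^3+(z)$ of $\calA$ has no zero over $\Theta$, so it contains such a
$v(c)$. We may therefore assume that $y_1\in(z)\calA$.

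\medskip\noindent{\em Step 3: general position elsewhere.}
Let $\calV\subset\C^\times$ be the finite set of values of $y_1$ on $\calZ$. For
large $e$, put
\[
 y:=y_1+\sum_{i,j}b_i^3z_jg_{ij},
\]
with general $g_{ij}\in\Q[z]$ of degree at most $e-3e_0-1$. Then $y$ is a section of
$\OO(eE_\infty-E_0)$, and the varying terms have no base point on $D_\theta-\calZ$.
By Bertini's theorem, for all $\theta\in\Theta$, all $v\in\calV\cup\{0\}$ and all
strata $T$, the section $y-v$ of $\OO(eE_\infty)$ vanishes transversally on
$(T\cap D_\theta)-(\calZ\cup E_0)$.

Write the locus $dx\wedge dy=0$ in $\calU$ as $\calC_1\cup\calC_2$, where $\calC_2$
is the union of the irreducible components that meet $\calZ$ and $\calC_1$ is the
union of the others. By Step~2, $\calC_2\subseteq\{b=0\}$. Consider a sequence as in
\eqref{E:limit}, with $\theta\in\Theta$. If it lies in $\calC_2$, then its limit is
in $\calZ$, so $y$ tends to an element of $\calV$. We claim that if it lies in
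$\calC_1$, then $y$ tends to an element of $\C-\calV$. Its limit is not in $\calZ$,
and there are three cases.

If $P\in E_0$, then $y\to0$. If $P\in D_\theta-(E_0\cup E_\infty)$, then $x$ and $y$
are regular at $(P,\theta)$ with dependent differentials, so $y(P,\theta)\notin\calV$
by transversality. Finally, we show that $P\in D_\theta\cap E_\infty$ cannot occur.
Locally $x=\sigma_c/h$ and $y=\tilde y/h^e$, where $h$ is a monomial in the $t_i$, in
which $t_1$, say, has exponent $k>0$. If $\tilde y(P,\theta)=0$, then $\sigma_c$,
$\tilde y$ and the $t_i$ are part of a coordinate system, so $dx\wedge dy\ne0$ at
nearby points of $\calU$. Otherwise, complete $\sigma_c$ and the $t_i$ to a coordinate
system. The vector field
$t_1\,\partial/\partial t_1+k\sigma_c\,\partial/\partial\sigma_c$ kills $x$, and its
value on $\log y$ tends to $-ek$. Since $dx\ne0$, we again have $dx\wedge dy\ne0$
nearby. This proves the claim.

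\medskip\noindent{\em Step 4: the polynomials.}
Rescale $y$ so that it has integer coefficients. Let $\Delta_i$ be the closure in
$\Aff^2\times\PP^1$ of the image of $\calC_i$ under $(c,x,y)$, and add the plane
$\eta=0$ to $\Delta_1$. By Step~3, over the semilocal ring of $\Aff^2_\Q$ at the
points $(\theta,0)$, the schemes $\Delta_1$ and $\Delta_2$ are disjoint and avoid
$\eta=\infty$. In particular they are finite over this ring. The closed fibres of
$\Delta_i$ are defined by monic polynomials in $\eta$ of positive degree. Replace these
by powers having a common degree. By Nakayama's lemma, they lift to one monic
polynomial $h_i$ vanishing on $\Delta_i$. The resultant of $\eta h_1$ and $h_2$ is a
unit. Replace $h_1$ by $\eta h_1$, and multiply both polynomials by a suitable element
of $\Z[c,\xi]$ that is nonzero at the points $(\theta,0)$.
\end{proof}

\begin{corollary}\label{C:special}
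Either some element of $\Lambda$ has no singular point, or there are $x\in\Lambda$,
$y\in(z)$, a nonempty finite set $S$ of primes, and $h_1,h_2\in\Z[\xi,\eta]$ of positive
degree in $\eta$, with the following properties.
\begin{enumerate}
\item[(i)] The function $x$ cuts out a smooth divisor on $U_\Q$, and all its singular
points lie over~$S$.
\item[(ii)] The function $(h_1h_2)(x,y)$ vanishes wherever $dx\wedge dy=0$ on $U_\Q$,
and $\eta$ divides $h_1$. The leading coefficients and the resultant of $h_1,h_2$ with
respect to $\eta$ have constant terms prime to $S$.
\item[(iii)] For $p\in S$, the scheme $U$ is smooth over $\Z_{(p)}$. The set $\Sigma_p$
of points of $U_{\F_p}$ where $x=dx=0$ has fewer than $p$ elements, and $h_2(x,y)$
vanishes on it.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $N$ so that $U$ is smooth over $\Z[1/N]$, and let
$\Sigma\subset U[1/N]\times\Aff^1$ be defined by $x=dx=0$. The generic fibre of $\Sigma$
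consists of the nodes. After enlarging $N$, we may assume that $\Sigma$ is empty if
$\Theta$ is. If $\Theta$ is nonempty, we may assume that $\Sigma$ has fewer than $p$
points over each $p\nmid N$, that $\delta(c,0)$ is a unit on $\Sigma$, and that
$h_2(c,x,y)$ vanishes at every point of $\Sigma$.

By Lemma~\ref{L:pencil}(i), there is an integer $c\notin\Theta$ such that $x_c$ has no
singular point over the primes dividing $N$. Let $S$ be the finite set of primes over which
$x_c$ has a singular point. If $S$ is empty, we have the first alternative. Otherwise
specialize $x,y,h_1,h_2$ at $c$. For $p\in S$, the scheme $\Sigma$ has a point above
$c\bmod p$, so $p\nmid\delta(c,0)$.
\end{proof}

From now on we assume the second alternative.

\section{Critical values on graphs}\label{S:belyi}

Let $q$ be the product of the primes in $S$. Let $R$ be the localization of $\Z[\xi]$ at
the polynomials whose constant term is prime to $q$. It is a normal semilocal domain, and
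$q$ lies in its Jacobson radical. Let $\overline R$ be its integral closure in an algebraic
closure of $\Q(\xi)$. Derivatives in this section are with respect to $\eta$.

\begin{lemma}\label{L:belyi}
Let $h\in R[\eta]$ be monic of degree $k\ge1$, and let $b\in R$. Then there is a monic
$\beta\in R[\eta]$, congruent modulo $q$ to $(\eta-b)^ih^j$ for some $i,j\ge1$, that maps
every root of $h\beta'$ into $qR$.
\end{lemma}

\begin{proof}
Put $\rho:=q\cdot(k!)^2$. We claim that for each Galois-stable set
$C\subset\rho\overline R$ of size $l\le k$, there is a monic nonconstant
$\gamma\in R[\eta]$, congruent to a power of $\eta$ modulo $\rho$, that maps $C$ and the roots
of $\gamma'$ into $\rho R$. For $l=0$, take $\gamma=\eta$. For $l\ge1$, put
$\gamma_1:=\prod_{\alpha\in C}(\eta-\alpha)\in R[\eta]$. If $l=1$, then $\gamma_1$ has no
critical point. If $l\ge2$, then the roots of $\gamma_1'$ lie in $(\rho/l)\overline R$, so
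the critical values of $\gamma_1$ lie in $(\rho/l)^l\overline R\subseteq\rho\overline R$.
There are at most $l-1$ of them. Induction gives a polynomial $\gamma_2$ for this set, and
$\gamma_2\circ\gamma_1$ proves the claim.

Now put $\beta_0:=(\eta-b)h^\rho$. A root $\alpha$ of $\beta_0'$ is a root of $h$ or of
$h+\rho(\eta-b)h'$. The latter polynomial has degree $k$, and its leading coefficient
$1+\rho k$ is a unit. So its roots are integral and satisfy $h(\alpha)\in\rho\overline R$.
Apply the claim to the set of their images under $\beta_0$, and take
$\beta:=\gamma\circ\beta_0$. The roots of $h$ are mapped to $\gamma(0)\in\rho R$.
\end{proof}

\begin{lemma}\label{L:graphs}
There is a square $\Pi$ of an element of $(z)$, and there are squares
$\varphi_1,\dots,\varphi_J\in\Z[\xi]$, such that
\begin{enumerate}
\item[(i)] $\Pi$ is nonzero at every point of $\Sigma_p$, for all $p\in S$;
\item[(ii)] at each point of $U_\Q$ where $dx\wedge d\Pi=0$, we have $\Pi=\varphi_j(x)$
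for some $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $h_1$ and $h_2$ by their leading coefficients to make them monic over $R$.
Lemma~\ref{L:belyi} with $h=h_1$ and $b=0$ gives a polynomial $\beta_1$. Since $h_1$ and its
factor $\eta$ are units in $R[\eta]/(h_2)$, so is $\beta_1$. Let $h_3$ be the characteristic
polynomial of $\beta_1$ acting on this algebra. Then $h_3(0)$ is a unit and $h_2$ divides
$h_3\circ\beta_1$. Lemma~\ref{L:belyi} with $h=h_3$ and $b=-1$ gives a polynomial $\beta_2$.

Put $\beta:=\beta_2\circ\beta_1$. By the chain rule, $\beta$ maps the roots of $h_1h_2\beta'$
to finitely many elements $a_j$ of $R$. Moreover $\beta\in(q,h_2)$, whereas $\beta(0)$ is a
unit of $R$, because $\beta_1(0)\in qR$. Let $w\in\Z[\xi]\cap R^\times$ be a common
denominator of $\beta$ and the $a_j$ that is divisible by the original leading coefficients
of $h_1$ and $h_2$. Put
\[
 \Pi:=\bigl(w^2\,(\beta-\beta(0))\bigr)^2\Big|_{\xi=x,\ \eta=y},\qquad
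 \varphi_j:=\bigl(w^2\,(a_j-\beta(0))\bigr)^2 .
\]
One of the $\varphi_j$ is $0$, since $0$ is a root of $h_1$. At a point of $\Sigma_p$ we have
$x=h_2=q=0$, which gives (i).

For (ii), we may assume that $\Pi\ne0$ at the point. Then $w(x)\ne0$, and
$\beta'\,dx\wedge dy=0$, so $h_1h_2\beta'$ vanishes there. This polynomial has constant leading
coefficient, so it divides a power of $\prod_j(\beta-a_j)$ in $\Q[\xi,1/w][\eta]$. Hence
$\beta=a_j$ at the point for some $j$.
\end{proof}

\section{Singular points of small norm}\label{S:small}

Sections \ref{S:small}--\ref{S:large} concern polynomials in one variable $x$, and their
notation is independent of what precedes. The {\em height} of a polynomial is the largest
absolute value of a coefficient. Its Mahler measure $\Mah$ is multiplicative, is at least $1$ on
$\Z[x]-\{0\}$, and is comparable to the height when the degree is bounded.

Fix $\kappa\ge1$, and fix $n$ sufficiently large in terms of $\kappa$. Fix $F_0\in\Z[x]$ with
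$F_0(0)\ne0$. Let $\calF_H$ be the set of $F\in\Z[x]$ of degree at most $n$ and height at most $H$
such that $F\equiv F_0\bmod x^\kappa$. Thus $\#\calF_H\asymp H^{n+1-\kappa}$. Implied constants
may depend on $n$, $F_0$ and $\varepsilon$, and $H$ is always large.

\begin{proposition}\label{P:tail}
For $Y>|F_0(0)|$, the fraction of $F\in\calF_H$ having a singular point on $\Aff^1_\Z$ of residue
characteristic greater than $Y$ is $O(1/Y)+o(1)$ as $H\to\infty$.
\end{proposition}

Estimates of this kind for all monic polynomials, and for all binary forms, are proved in
\cite{BSW1,BSW2}. Their savings are too small to allow us to prescribe coefficients, so we argue
differently.

Let $\mm$ be a singular point of $F\in\calF_H$, of residue characteristic $p\nmid F_0(0)$ and norm
$Q=p^f$. Then $x\notin\mm$, and $2f\le n$ because $F\not\equiv0\bmod p$. The polynomials of degree at
most $f\le n-\kappa$ fill $Q^2p$ classes modulo $\mm^2$. Since there are at most $Q$ maximal ideals
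of norm $Q$, we obtain a local bound:
\begin{equation}\label{E:local}
 \text{the $p$-adic density of $F$ with a singular point over $p$ is at most }
 \sum_{\mm\ni p}\frac1{Q^2p}\le\frac2{p^2}.
\end{equation}

By Hilbert's irreducibility theorem, we may discard those $F$ that are not irreducible of degree $n$
over $\Q$. We do so in the three lemmas on singularities below, and we consider only singular points
with $p>Y$.

A primitive separable binary form $g$ of degree $j$ defines a subscheme $D_g\subset\PP^1_\Z$ that is
finite and flat over $\Z$. Its coordinate ring has discriminant $\disc g$ \cite{Wood11}. If $g$ is
irreducible with root field $K$ and has a singular point of norm $Q$, then $Q$ divides the index of
this ring in $\OO_K$. Hence
\begin{equation}\label{E:index}
 Q^2\disc K\ \text{ divides }\ \disc g .
\end{equation}

\begin{lemma}[Singularities of small norm]\label{L:small}
The fraction of $F\in\calF_H$ having a singular point with $Q\le H^{n/300}$ is $O(1/Y)+o(1)$.
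\end{lemma}

\begin{proof}
Put $k:=\lfloor n/10\rfloor$ and $B:=H^{1/10}$. Call a polynomial {\em short} if it has degree at most
$k$ and height at most $B$.

Suppose first that $\mm$ contains nonzero short polynomials $w_1,w_2$ that are coprime in $\Q[x]$. This
includes the case $p\le B$. The lattice of polynomials of degree at most $n-\kappa$ in $\mm^2$ has index
at least $Q^2p$. It is spanned over $\Q$ by its elements $x^iw_1^2$ and $x^iw_2^2$, which have height
$O(B^2)$. So the fraction of $F\in\calF_H$ lying in $\mm^2$ is $O(1/(Q^2p))$. The sum over all such $\mm$
is $O(1/Y)$.

For the remaining $\mm$ we use a form of Ekedahl's sieve \cite{Ek}. Here $p>B$. By the pigeonhole
principle, $\mm$ contains a nonzero polynomial of degree at most $k/2$ and height at most $B^{9/10}$. It
therefore contains an irreducible $w\in\Z[x]$ of degree $j$ with $1\le j\le k/2$ and
$\mu:=\Mah(w)\ll B^{9/10}$. Every short element of $\mm$ is divisible by $w$.

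Fix $w$. A class modulo $w$ contains $O((B/\mu)^{k+1-j})$ short polynomials. So there is a set $T$ of
short polynomials with nonnegative coefficients, pairwise incongruent modulo $w$, with
\[
 \#T\gg B^j\mu^{k+1-j}\ge B\mu^{j+1}.
\]
They are also pairwise incongruent modulo each $\mm$ attached to $w$. For each $F$ with a singular point
attached to $w$, choose one such point $\mm$. For $u\in T$, put
\[
 \tilde F:=\begin{cases}F+x^\kappa wu,&\text{if $w\notin\mm^2$,}\\
 F+x^\kappa u,&\text{if $w\in\mm^2$.}\end{cases}
\]
Then $\tilde F\in\calF_{2H}$. In the first case $p$ divides $\Res(w,\tilde F)\ne0$, and in the second $p$
divides $\disc w\ne0$. As $p>B$ and $w\in\mm$, the polynomial $\tilde F$ leaves $O(1)$ possibilities for
$\mm$. Given $\mm$, the class of $\tilde F$ modulo $\mm^2$ determines $u$ modulo $\mm$, hence $u$ and $F$.
So these $F$ make up a fraction $O(B^{-1}\mu^{-j-1})$ of $\calF_H$. The sum over $w$ is $O(B^{-1}\log H)$.
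\end{proof}

\section{Singular points of medium norm}\label{S:medium}

We will again add to $F$ the multiples of an auxiliary polynomial $g\in\mm$. The results are tangent to
$D_g$ at $\mm$, and we count them by means of the $2$-torsion in $\Pic D_g$.

Let $g$ be a primitive separable binary form of degree $j$. The dualizing sheaf of $D=D_g$ is
$\OO_D(j-2)$. Its trace map fits in an exact sequence
\[
 0\to H^0(\PP^1_\Z,\OO(j-2))\to H^0(D,\OO_D(j-2))\xrightarrow{\ \tau\ }\Z\to0,
\]
and gives a perfect pairing $H^0(\calL)\times H^0(\calL^{-1}(j-2))\to\Z$ for each line bundle $\calL$
on $D$.

The next lemma uses the parametrization by pairs of symmetric matrices in \cite{Wood14}. Sharper averages
for irreducible forms of odd degree are in \cite{HSV}, and related orbit counts underlie \cite{BSW1,BSW2}.
We need only a crude bound, but in all degrees.

\begin{lemma}\label{L:torsion}
Fix $j\ge1$. The sum of $\#\Pic(D_g)[2]$ over primitive irreducible $g\in\Z[x]$ of degree $j$ with
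$\Mah(g)\le G$ is $O(G^{j+2+\varepsilon})$.
\end{lemma}

\begin{proof}
The case $j=1$ is clear. If $j$ is even, multiply the binary form $g$ by the linear form vanishing at
infinity. The new Picard group is finite and surjects onto the old one, so it has at least as much
$2$-torsion. It therefore suffices to prove the bound $O(G^{N+1+\varepsilon})$ for primitive separable binary
forms $g$ of odd degree $N\ge3$.

The number of classes of line bundles $\calL$ on $D_g$ with $\calL^2\simeq\OO(N-3)$ is $\#\Pic(D_g)[2]$. For
such an $\calL$, the homogeneous coordinates $X_0,X_1$ give symmetric forms $A_i(u,v):=\tau(X_iuv)$ on the
lattice $H^0(\calL)$ of rank $N$. By duality, $A_i$ is the multiplication map
$X_i\colon H^0(\calL)\to H^0(\calL(1))$. Thus $\det(X_1A_0-X_0A_1)=\pm g$, and the pair $(A_0,A_1)$ determines the
module structure of $H^0(\calL)$. So it suffices to count these pairs up to change of basis.

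Over $\C$, the roots of $g$ split $H^0(\calL)$ into lines $\C e_k$ that are orthogonal for both forms. Declare
them orthogonal for a Hermitian norm with $\|e_k\|^2=\max_i|A_i(e_k,e_k)|$. This norm is invariant under
conjugation, it satisfies $|A_i(u,v)|\le\|u\|\|v\|$, and the square of the covolume of $H^0(\calL)$ is $\Mah(g)$.
Choose a reduced basis $v_1,\dots,v_N$, and powers of two $\lambda_1\le\dots\le\lambda_N$ with
$\|v_i\|\le\lambda_i\ll\|v_i\|$. Then $\prod\lambda_i^2\ll G$. Moreover
\begin{equation}\label{E:cusp}
 \lambda_i\lambda_{N-i}\ge1\qquad(1\le i<N).
\end{equation}
Indeed, if this failed for some $i<N/2$, both matrices would have a zero block of size $i\times(N-i)$ in the upper
left corner. By symmetry, $g$ would be divisible by the square of an $i\times i$ determinant.

By \eqref{E:cusp}, there are $O(G^\varepsilon)$ possible tuples $(\lambda_i)$. Fix one. The number of pairs of
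symmetric integer matrices with $(i,k)$ entries $O(\lambda_i\lambda_k)$ is
\[
 \ll\prod_{i\le k}\max(1,\lambda_i\lambda_k)^2
 =\Bigl(\prod_i\lambda_i\Bigr)^{2N+2}\,
 \prod_{i,k}\max\Bigl(1,\frac1{\lambda_i\lambda_k}\Bigr)\,
 \prod_i\max\Bigl(1,\frac1{\lambda_i^2}\Bigr).
\]
By \eqref{E:cusp}, the $(i,k)$ factor of the middle product is $1$ if $i+k\ge N$, and is at most
$\lambda_{N-i}/\lambda_k$ otherwise. The $i$-th factor of the last product is at most $\lambda_N/\lambda_i$. So the
number of pairs is $O(G^{N+1}\prod_{i<k}\lambda_k/\lambda_i)$.

On the other hand, adding to each $v_k$ multiples of the earlier $v_i$ gives at least
$\prod_{i<k}\lambda_k/\lambda_i$ bases with lengths $O(\lambda_k)$. At most $2^N$ bases give the same pair of matrices,
since an automorphism of both forms acts by $\pm1$ on each $\C e_k$. Hence each tuple accounts for $O(G^{N+1})$
classes.
\end{proof}

Let $g\in\Z[x]$ be primitive and irreducible of degree $j$, with $1\le j<n$. Say that $g$ is {\em minimal} for a maximal
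ideal $\mm$ if $g\in\mm-\mm^2$ and no nonzero element of $\mm$ of degree at most $j$ has smaller Mahler measure.

\begin{lemma}\label{L:tangent}
Fix such a $g$ with $\mu:=\Mah(g)\le H$, and let $1\le Q\le H^n$. Consider the pairs $(\mm,\tilde F)$ such that $\mm$ has
norm in $(Q/2,Q]$, the polynomial $g$ is minimal for $\mm$, and $\tilde F\in\mm^2+(g)$ has degree at most $n$, has height
$O(H)$, and is not divisible by $g$. The number of these pairs is
\[
 \ll H^{n+1+\varepsilon}\,\#\Pic(D_g)[2]/Q .
\]
\end{lemma}

\begin{proof}
View $g$ and $\tilde F$ as binary forms of degrees $j$ and $n$, and $\mm$ as a closed point of $D:=D_g$. One of the integers
$0,\dots,j$ is at distance at least $1/2$ from all roots of $g$. Move it to infinity by a bounded element of
$\operatorname{GL}_2(\Z)$. Then the roots of $g$ are $O(1)$, and its leading coefficient $a_0$ satisfies $|a_0|\asymp\mu$.
Heights change by bounded factors.

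Give $K_\R:=\R[x]/(g)$ the Lebesgue measure and the supremum norm for the basis $1,\dots,x^{j-1}$. Since $g/a_0$ is monic with
bounded coefficients, we can scale the norm by a bounded factor to make it submultiplicative, and then $\|\tilde F\|\ll H$.
Multiplication by $\phi\in K_\R$ scales the measure by $|\Nm\phi|$.

As $D$ is regular at $\mm$, the divisor of the section $\tilde F$ of $\OO_D(n)$ is $2\mm+\fa$ for an effective Cartier divisor
$\fa$. At the cost of a factor $O(\log H)$, we fix $t$ with $|\Nm\tilde F|\asymp tH^j$. Then $\fa$ has norm $O(X)$, where
$X:=tH^j\mu^n/Q^2$. We sort the pairs by three invariants.

\medskip\noindent{\em The divisor $\fa$.}
There are $O(XH^\varepsilon)$ possibilities. To see this, let $R_p$ be the coordinate ring of $D\otimes\Z_p$, with Haar measure
$1$. The generators of a principal ideal of index $p^i$ form a set of measure at least $2^{-j}p^{-i}$, so there are at most
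$2^jp^i$ such ideals. If $p\nmid\disc g$, there are at most $(i+1)^j$. Write the norm of $\fa$ as $d_1d_2$, where $d_1$ divides a
power of $\disc g$ and $d_2$ is prime to $\disc g$. There are $O(H^\varepsilon)$ choices for $d_1$, then $O(X/d_1)$ for $d_2$, and
then $O(d_1H^\varepsilon)$ for $\fa$.

\medskip\noindent{\em The class of $\mm$ in $\Pic D$.}
Given $\fa$, there are at most $\#\Pic(D)[2]$ possibilities.

\medskip\noindent{\em The position of $\tilde F$ in $K_\R$.}
Let $\Omega$ be the ball of radius $1/10$ around $1$. Choose a maximal family of our elements $\tilde F$ for which the sets
$\tilde F\Omega$ are disjoint. These sets have measure $\asymp tH^j$ and lie in a ball of radius $O(H)$, so there are $O(1/t)$ of
them. This divides all the $\tilde F$ into $O(1/t)$ cells such that the ratio of two elements of one cell is within $1/2$ of $1$.

\medskip
The three invariants take $O(H^\varepsilon H^j\mu^nQ^{-2}\#\Pic(D)[2])$ values. If $(\mm,\tilde F)$ and $(\mm_0,\tilde F_0)$ have
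the same invariants, then $\tilde F/\tilde F_0=v\phi^2$ on $D$, where $v$ is a unit and $\divv\phi=\mm-\mm_0$. There are at most
$2^j$ units modulo squares. So after dividing each class into $O(1)$ parts and choosing a base pair $(\mm_0,\tilde F_0)$ in each, we
may take $v=1$. Then $\phi$ is the square root given by the binomial series, multiplied by one of the at most $2^j$ square roots of
$1$ in $K_\R$. After dividing and choosing base pairs once more, we have $\|\phi\|\ll1$.

Thus $\phi$ is a bounded element of the lattice $\Lambda_0:=H^0(\OO_D(\mm_0))$. Comparing discriminants shows that $H^0(\OO_D)$ has
covolume $|a_0|^{j-1}$, so $\Lambda_0$ has covolume $\asymp\mu^{j-1}/Q$. We claim that its successive minima are $O(1)$.

Up to sign, $a_0\tau$ is the coefficient of $x^{j-1}$. So the pairing $a_0\tau(\phi\psi)$ on $K_\R$ has a bounded matrix of determinant
$\pm1$, and the dual of $\Lambda_0$ for this pairing is $a_0^{-1}H^0(\OO_D(j-2)(-\mm_0))$. Let $h\in H^0(\OO_D(j-2)(-\mm_0))$, and suppose
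that $\|h\|/|a_0|$ is less than a small constant. Then $|\tau(h)|<1$, so $\tau(h)=0$. Hence $h$ is an integral binary form of degree
$j-2$ that vanishes at $\mm_0$ and has small height compared to $\mu$. Since $g$ is minimal for $\mm_0$, we get $h=0$. The claim follows
by transference.

There are therefore $O(Q/\mu^{j-1})$ possibilities for $\phi$, and $\phi$ determines $\mm$ and $\tilde F\bmod g$. Each class modulo $g$
contains $O((H/\mu)^{n+1-j})$ polynomials $\tilde F$. In total, the number of pairs is
\[
 \ll H^\varepsilon\,\frac{H^j\mu^n}{Q^2}\,\#\Pic(D)[2]\cdot\frac{Q}{\mu^{j-1}}\cdot\Bigl(\frac H\mu\Bigr)^{n+1-j},
\]
as required.
\end{proof}

\begin{lemma}[Singularities of medium norm]\label{L:medium}
The fraction of $F\in\calF_H$ having a singular point with $H^{n/300}<Q\le H^{n-n^{2/3}}$ is $o(1)$.
\end{lemma}

\begin{proof}
Put $e:=n-\lceil n^{2/3}/2\rceil$ and $\alpha:=n^{-1/3}/2$. For each such $F$, choose a singular point $\mm$ in the stated range. Choose
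a nonzero $g\in\mm$ of degree at most $e$ with least Mahler measure; we may take it irreducible in $\Z[x]$. By the pigeonhole principle,
\[
 \Mah(g)\ll Q^{1/(e+1)}\le H^{1-\alpha}.
\]
Since $p\ge Q^{2/n}$, the polynomial $g$ is not constant. Since $\disc g\ll\Mah(g)^{2e-2}=o(Q^2)$, we have $g\notin\mm^2$ by
\eqref{E:index}. So $g$ is minimal for $\mm$.

Let $u$ run over the polynomials of degree at most $\sqrt n$ with integer coefficients in $[0,H^\alpha]$. There are at least
$H^{n^{1/6}/2}$ of them. They are pairwise incongruent modulo $\mm$, because a nonzero difference $u'\in\mm$ would give
\[
 Q\le|\Res(u',F)|\ll H^{\sqrt n+\alpha n},
\]
which is false for large $n$. The polynomial $\tilde F:=F+gu$ satisfies the conditions of Lemma~\ref{L:tangent}. The triple
$(g,\mm,\tilde F)$ determines $u$ modulo $\mm$, hence $u$ and $F$.

By Lemmas \ref{L:torsion} and~\ref{L:tangent}, the number of triples with norm in $(Q/2,Q]$ is
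\[
 \ll H^{n+1+\varepsilon}\,Q^{(e+2)/(e+1)}/Q\ll H^{n+2+\varepsilon}.
\]
So the number of $F$ is $O(H^{n+3-n^{1/6}/2})$. This is $o(H^{n+1-\kappa})$ for large $n$.
\end{proof}

\section{Singular points of large norm}\label{S:large}

Lemke Oliver and Thorne \cite{LOT} proved that there is an absolute constant $C$ such that, for $n\ge6$, there are
$O_n(X^{C(\log n)^2})$ number fields of degree $n$ with discriminant at most $X$ in absolute value.

\begin{lemma}[Singularities of large norm]\label{L:large}
The fraction of $F\in\calF_H$ having a singular point with $Q>H^{n-n^{2/3}}$ is $o(1)$.
\end{lemma}

\begin{proof}
Apply \eqref{E:index} to the primitive part of $F$. Its root field $K$ has $\disc K\ll H^{2n^{2/3}}$, so for large $n$ there are
$O(H^{n/2})$ possible fields. Fix $K$, and let $\theta\in K$ be a root of $F$. The numerator and denominator ideals of $\theta$ have norm at
most $H$, which leaves $O(H^{2+\varepsilon})$ possibilities for the ideal $(\theta)$. The conjugates of $\theta$ have absolute values between
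$1/(2H)$ and $2H$. Only $O(1)$ units of $K$ have all conjugates bounded by a given constant, so each ideal has $O((\log H)^n)$ such generators.
Finally, $\theta$ and $F(0)$ determine $F$. The total is $O(H^{n/2+3})$.
\end{proof}

Lemmas \ref{L:small}, \ref{L:medium} and~\ref{L:large} together prove Proposition~\ref{P:tail}.

\section{Conclusion}

We need one more lemma, to pass from the plane back to $U$.

\begin{lemma}\label{L:spread}
Let $\psi\colon U\to\Aff^2_\Z$ be a morphism of finite type, and let $W\subset\Aff^2_\Z$ be an integral locally closed subscheme that dominates
$\Spec\Z$. Then $W$ has a dense open subset $W^\circ$ with the following property. If $\Phi\in\Z[\xi,\eta]$, and $P$ is a singular point of
$\Phi\circ\psi$ with $\psi(P)\in W^\circ$, then $\psi(P)$ is a singular point of $\Phi|_W$.
\end{lemma}

\begin{proof}
The fibre of $\psi$ over the generic point of $W$ has characteristic $0$, so as a set it is a finite union of smooth locally closed subschemes.
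Spreading out, we cover $\psi^{-1}(W^\circ)$ by locally closed subschemes $T$ that are smooth over $W^\circ$. If $P\in T$, then $P$ is a singular point
of $(\Phi\circ\psi)|_T$, and a smooth morphism is injective on Zariski cotangent spaces.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:core}]
Let $x$, $S$, $\Pi$ and $\varphi_1,\dots,\varphi_J$ be as in Corollary~\ref{C:special} and Lemma~\ref{L:graphs}. Put
$\psi:=(x,\Pi)\colon U\to\Aff^2_\Z$. We will choose an integer $L$ and a polynomial $g\in\Z[\xi]$ so that
\[
 f:=\Phi\circ\psi,\qquad\text{where }\ \Phi:=\xi+\xi^2g(\xi)+L\eta,
\]
has no singular point. This suffices, since $f\in\Lambda+(z)^2$.

Apply Lemma~\ref{L:spread} to the graphs $W_j:=\{\eta=\varphi_j(\xi),\ \xi\ne0\}$. The generic fibres of the sets $W_j-W_j^\circ$ consist of finitely many
closed points $(\theta,\varphi_j(\theta))$ with $\theta\ne0$. Call these pairs $(j,\theta)$ {\em exceptional}, and apply Lemma~\ref{L:spread} to the closures of
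these points too. Let $C$ be $2J$ plus the sum of the degrees $[\Q(\theta):\Q]$ over the exceptional pairs.

Choose a positive integer $N$, divisible by the primes in $S$, by all primes up to $2C$, and by the nonzero $\varphi_j(0)$, such that the following hold over
$\Z[1/N]$.
\begin{enumerate}
\item[(a)] The scheme $U$ is smooth, and $x$ and $dx$ have no common zero.
\item[(b)] The morphism $\psi$ is smooth at every point with $x\ne0$ whose image lies on no $W_j$.
\item[(c)] For each exceptional pair, $\theta$ is a unit and generates the ring of integers of $\Q(\theta)$, and Lemma~\ref{L:spread} holds on the whole
closure of $(\theta,\varphi_j(\theta))$. These closures cover the sets $W_j-W_j^\circ$.
\end{enumerate}
Here (b) is possible by Lemma~\ref{L:graphs}(ii).

\medskip\noindent{\em The primes dividing $L$.}
Let $p\in S$ and $P\in\Sigma_p$. Since $p\notin\mm_P^2$ and $\Pi(P)\ne0$, at most one $u\in\F_p$ makes $x+pu\Pi$ singular at $P$. As $\#\Sigma_p<p$, there is
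a $u_p$ such that $x+pu_p\Pi$ has no singular point over $p$. Choose $L\ne0$ with $L\equiv pu_p\bmod p^2$ for $p\in S$, and $L\equiv0\bmod p^2$ for the other
primes dividing $N$. We will take $g\in L^2\Z[\xi]$.

Then $f$ has no singular point over any $p\mid L$. For $p\in S$, this holds by the choice of $u_p$. For the other $p\mid N$, we have $f\equiv x\bmod p^2$. For
$p\nmid N$, we have $f\equiv x\bmod p$, and (a) applies.

\medskip\noindent{\em The other primes.}
Let $P$ be a closed point over $p\nmid L$ with $f(P)=0$. If $x(P)=0$, then $\Pi(P)=0$. Since $\Pi$ is a square, $f\equiv x\bmod\mm_P^2$, so $P$ is not singular, by (a).
Suppose that $x(P)\ne0$. If $\psi(P)$ lies on no $W_j$, then $P$ is not singular, by (b) and because $\partial\Phi/\partial\eta=L$ is a unit. Put
\[
 F_j:=\xi+\xi^2g(\xi)+L\varphi_j(\xi).
\]
By Lemma~\ref{L:spread} and (c), it remains to choose $g$ so that for every $p\nmid L$:
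\begin{enumerate}
\item[(1)] no $F_j$ has a singular point over $p$ with $\xi\ne0$;
\item[(2)] for each exceptional pair, $F_j(\theta)$ is not divisible by the square of a prime $\pp$ of $\Q(\theta)$ above $p$.
\end{enumerate}

Fix a large $n$, and choose $g$ at random among the elements of $L^2\Z[\xi]$ of degree at most $n-2$ and height at most $H$. If $\varphi_j(0)\ne0$, then $F_j$ lies in a
fixed class modulo $\xi^2$, and its constant term is a unit in $\Z[1/L]$. If $\varphi_j(0)=0$, then $\xi^2$ divides the square $\varphi_j$, so
$F_j/\xi\equiv1\bmod\xi$. In either case $F_j$ or $F_j/\xi$ runs over a positive fraction of a family $\calF_{2H}$ as in Section~\ref{S:small}, with $\kappa\le2$.

By \eqref{E:local}, condition (1) fails at a given $p$ with limiting probability at most $2J/p^2$. By (c), the value $F_j(\theta)$ is equidistributed modulo $\pp^2$.
So, for any fixed $Y$, the limiting probability that (1) or (2) fails at some $p\le Y$ with $p\nmid L$ is at most
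\[
 \sum_{p>2C}\frac C{p^2}<\frac12 .
\]
By Proposition~\ref{P:tail}, condition (1) fails at some $p>Y$ with probability $O(1/Y)+o(1)$.

For (2), put $k:=[\Q(\theta):\Q]$, and fix all but the lowest $k$ coefficients of $g$. Then $F_j(\theta)$ runs over $\asymp H^k$ elements of size $O(H)$ in a fixed
fractional ideal. A nonzero element of this ideal that is divisible by $\pp^2$ has size $\gg(\Nm\pp)^{2/k}$. So, apart from the value $0$, only primes with
$\Nm\pp\ll H^{k/2}$ occur, and each accounts for $O(H^k/(\Nm\pp)^2)$ values. Hence (2) also fails at some $p>Y$ with probability $O(1/Y)+o(1)$.

Taking $Y$ large and then $H$ large, we obtain a $g$ satisfying (1) and (2) for all $p\nmid L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Call $s\in M$ {\em transverse} at a closed point $P\in U$ if $s(P)\ne0$, or if its $r$ coordinates in a local basis are linearly independent in $\mm_P/\mm_P^2$. We show
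by noetherian induction that for each closed $Y\subseteq U$, the given coset contains an element that is transverse at all closed points of $Y$. The case $Y=U$ is the
theorem.

Suppose that $Y\ne\emptyset$. Choose $a\in I$, nonzero at some point of $Y$, such that $U_a:=U-V(a)$ is closed in $\Spec A[1/a]$ and $M|_{U_a}$ has a basis
$e_1,\dots,e_r\in M$. Then $U_a=\Spec A'[1/a]$ for a quotient $A'$ of $A$. By induction, the coset contains an element $s$ that is transverse along $Y\cap V(a)$. On
$U_a$, write $a^ks=\sum f_ie_i$ with $f_i\in A'$.

Apply Proposition~\ref{P:core}, with $a^{k+2}$ in place of $a$, to the rings $A'$, $A'/(f_1')$, $A'/(f_1',f_2'),\dots$ in turn. This gives elements
$f_i'=f_i+a^{k+2}t_i$ such that $f_i'$ has no singular point on $U_a\cap\{f_1'=\dots=f_{i-1}'=0\}$. The proposition applies because this scheme is regular of pure
dimension $m-i+1\ge3$. Lift the $t_i$ to $A$. Then $s+a^2\sum t_ie_i$ lies in the given coset and is transverse on $U_a$. It is congruent to $s$ modulo $a^2$, so it is
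still transverse along $Y\cap V(a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:containing}]
The condition in (ii) is clearly necessary. Conversely, given $f$, apply Theorem~\ref{T:main} with $M=A=\Z[x_1,\dots,x_n]$, with $I$ the square of the ideal of $Z$, and with
$U=X-V$. We obtain an element of $f+I$ with no singular point on $X-V$. It has none in $V$ either, because $I$ maps into $\mm_{X,P}^2$ for $P\in V$.

In the situation of (i), the conormal sheaf of $V$ in $X$ is locally free of rank at least $m-\ell>\dim V$. As $V$ is affine, Serre's splitting theorem \cite{Serre} gives a
nowhere vanishing section. Lift it to a polynomial $f$ vanishing on $Z$. Since $V$ is regular, the fibre of the conormal sheaf at $P\in V$ injects into
$\mm_{X,P}/\mm_{X,P}^2$. So $f|_X$ has no singular point in $V$, and (ii) applies.
\end{proof}

\end{document}
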